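\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\boldsymbol\Gamma}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Vortex relative equilibria outside a set of linear codimension]
{Finiteness of rotating relative equilibria of $N$ vortices outside a set of codimension linear in $N$}
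\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the nonzero circulations, of arbitrary signs, for which $N$
planar point vortices have infinitely many rotating relative equilibria lie
in an algebraic set of codimension at least $(N-95)/40$. This set is
contained in a union of quadrics with coefficients $0,\pm1$, and it is
nonempty whenever $N\equiv1\pmod4$. The proof shows that the positions in an
exceptional family of codimension $r$ depend on only $O(r)$ parameters, while
the positions determine the circulations up to $\sqrt N$ parameters.
\end{abstract}
\maketitle

\section{Introduction}

Let $N\ge2$ point vortices have circulations
$\G=(\Gamma_1,\ldots,\Gamma_N)\in(\R^*)^N$. Distinct labeled points
$q_1,\ldots,q_N$ of the plane form a \emph{rotating relative equilibrium} if
\begin{equation}\label{eq:physical}
 \lambda(q_i-c)=\sum_{j\ne i}\Gamma_j\frac{q_i-q_j}{|q_i-q_j|^2},
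 \qquad 1\le i\le N,
\end{equation}
for some center $c$ and some $\lambda\in\R^*$. Configurations are counted up
to orientation-preserving similarity. For $k\in\Z^{\binom N2}$, let
\[
 Q_k(\G)=\sum_{i<j}k_{ij}\Gamma_i\Gamma_j .
\]
Xue \cite{Xue} proved that there are at most $N^{2N}$ rotating relative
equilibria unless $\G$ lies on one of the hypersurfaces $Q_k=0$ with
$0<\|k\|_\infty\le2N^{2N}$. We replace these hypersurfaces by a set whose
codimension grows linearly with $N$.

\begin{theorem}\label{thm:main}
For every $N\ge2$ there is an algebraic set $\F_N\subset\C^N$, defined over
$\Q$, with the following properties.
\begin{enumerate}
\item[(i)] Each $\G\in(\R^*)^N\setminus\F_N$ has at most $N^{2N}$ rotating
relative equilibria.
\item[(ii)] Every irreducible component of $\F_N$ has codimension at least
\[
 \frac{N-95}{40}.
\]
\item[(iii)] Every irreducible component of $\F_N$ lies on a quadric $Q_k=0$
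with $\|k\|_\infty=1$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Constrained circulations]\label{cor:constraints}
Impose fewer than $(N-95)/40$ arbitrary polynomial equations on $\G$. Then
$\F_N$ contains no irreducible component of their solution set. In
particular, if $H\subset\R^N$ is any affine subspace of codimension less than
$(N-95)/40$, the bound $N^{2N}$ holds on a relatively open, dense subset of
full measure in $H\cap(\R^*)^N$.
\end{corollary}

An exceptional set is unavoidable for infinitely many $N$.

\begin{proposition}\label{prop:example}
For every $m\ge1$, the $4m+1$ circulations $(1,\ldots,1,-\frac12)$ have a
continuum of rotating relative equilibria.
\end{proposition}

The linear order of growth in (ii) is the largest possible. We have not
optimized the constants, and (ii) adds nothing to (iii) when $N\le135$. Two
stronger statements remain unproved here: that $\F_N$ consists of finitely
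many lines through the origin, and that every positive $\G$ has finitely
many relative equilibria.

\subsection{Literature review}
The question is the vortex analogue of Smale's sixth problem \cite{Smale}.
O'Neil \cite{ONeil} began the systematic counting of stationary vortex
configurations. For four vortices, Hampton and Moeckel \cite{HM} obtained
finiteness under nonvanishing conditions on sums of circulations, and Yu
\cite{Yu} obtained it for all nonzero circulations. Yu and Zhu \cite{YZ},
using the method of Albouy and Kaloshin \cite{AK}, proved finiteness for five
vortices outside a set of codimension two, and for five circulations of one
sign. For arbitrary $N$, the closest result is Xue's theorem quoted above,
which also covers generic circulations of total sum zero. Liu and Liu
\cite{LL} have since proved generic finiteness in the planar Newtonian
$N$-body problem, also on every hyperplane through the origin that contains
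a positive mass vector. None of these works gives a codimension that grows
with $N$.

We take from \cite{Xue} the complex normalization, the B\'ezout count and the
residue relation \eqref{eq:residue}. Our refinement \eqref{eq:levels} of that
relation resembles the depth balances in \cite[Lemma~2]{LL}. Valuations of
the two complex coordinate differences are a known tool for flexible planar
frameworks \cite{GLS}. Treating the vortex equations as a linear system for
the circulations is also standard; see \cite{NO}. The main new step is the
dimension count in Section~\ref{sec:rigidity}.

The case $m=1$ of Proposition~\ref{prop:example} is Roberts' continuum
\cite{Roberts}; see also \cite{YZ}. For general $m$ the vortices lie on two
perpendicular lines, a setting studied by Aref \cite{Aref}, and the family
follows the motion of Dixon's bipartite linkage \cite{Dixon}.

\section{A curve of solutions over each exceptional component}

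Write $[N]=\{1,\ldots,N\}$, $z_{ij}=z_i-z_j$, $w_{ij}=w_i-w_j$ and
$s_{ij}=z_{ij}w_{ij}$. Following \cite{Xue}, for $\G\in(\C^*)^N$ let $X_{\G}$
be the set of $(z,w)\in\C^{2N}$ with $z_{21}=1$, with $s_{ij}\ne0$ for
$i\ne j$, and with
\begin{equation}\label{eq:complex}
 z_i=\sum_{j\ne i}\frac{\Gamma_j}{w_{ij}},\qquad
 w_i=\sum_{j\ne i}\frac{\Gamma_j}{z_{ij}},\qquad i\in[N].
\end{equation}

\begin{lemma}[Xue]\label{lem:xue}
For real $\G$, the number of rotating relative equilibria is at most
$\#X_{\G}$. If $X_{\G}$ is finite, then $\#X_{\G}\le N^{2N}$.
\end{lemma}

\begin{proof}
Regard $\zeta_i=q_i-c$ as complex numbers, so that \eqref{eq:physical} reads
\begin{equation}\label{eq:zeta}
 \lambda\overline{\zeta_i}=\sum_{j\ne i}\frac{\Gamma_j}{\zeta_i-\zeta_j}.
\end{equation}
With $a=\zeta_2-\zeta_1$, the point $z=\zeta/a$, $w=\lambda a\overline\zeta$
belongs to $X_{\G}$, and $z$ determines the similarity class. After clearing
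denominators, $X_{\G}$ is an open subset of the zero set of $2N$ polynomials
of degree at most $N$ on the hyperplane $z_{21}=1$. By B\'ezout's inequality
this zero set has at most $N^{2N}$ isolated points.
\end{proof}

By Chevalley's theorem, the set of $\G\in(\C^*)^N$ with $X_{\G}$ infinite is
constructible over $\Q$. \emph{We define $\F_N$ to be its Zariski closure.}

Fix an irreducible component $\B$ of $\F_N$, and let $r$ be its codimension.
We work in an algebraically closed field $\Omega$ of infinite transcendence
degree over $\C$. From now on $\G\in\Omega^N$ is a generic point of $\B$, and
$K$ is the algebraic closure of $\C(\G)$. The constructible set above
contains a dense open subset of $\B$. Hence the variety $X_{\G}$ over $K$
contains an irreducible curve $C$. Let $p=(z,w)$ and $p'=(z',w')$ be
independent generic points of $C$ over $K$. Then
\begin{equation}\label{eq:trdeg}
 \trdeg_{\C}\C(\G,p,p')=N-r+2,\qquad K(p)\cap K(p')=K.
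\end{equation}
Put
\[
 x_i=(z_i,w_i,z_i',w_i')\in\Omega^4,\qquad s_{ij}'=z_{ij}'w_{ij}' .
\]
Elements of $K(p)$ are rational functions on the smooth projective model
$\widehat C$ of $C$, and the constants are the elements of $K$.

For $A\subset[N]$, call the tuple $z_A=(z_i)_{i\in A}$ \emph{rigid} if all
ratios of its differences lie in $K$, and likewise for $w_A$. Call $A$
\emph{frozen} if all cross-ratios of $z_A$ and all cross-ratios of $w_A$ lie
in $K$. We shall use three facts.
\begin{enumerate}
\item[(R1)] A rigid $z_A$ is affinely equivalent to $z_A'$. Conversely, $z_A$
is rigid if it is affinely equivalent to any tuple of coordinates of $p'$.
The same holds for $w_A$. If each of $z_A,w_A$ is M\"obius equivalent to
$z_A'$ or $w_A'$, then $A$ is frozen.
\item[(R2)] Two frozen sets with three common elements have frozen union.
\item[(R3)] Neither $z_{[N]}$ nor $w_{[N]}$ is rigid.
\end{enumerate}
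Fact (R1) follows from \eqref{eq:trdeg}. For (R2), send the three common
points to $0,1,\infty$. For (R3), if $z_{[N]}$ were rigid, then $z_{21}=1$
would give $z_{ij}\in K$. Equations \eqref{eq:complex} would then give
$w_i\in K$ and $z_i\in K$, which is impossible on a curve. If $w_{[N]}$ were
rigid, \eqref{eq:complex} would make $z_{[N]}$ rigid.

\begin{proposition}\label{prop:levels}
Let $P\in\widehat C$, $a_{ij}=\ord_Pz_{ij}$ and $b_{ij}=\ord_Pw_{ij}$. As
Laurent polynomials in $\lambda$,
\begin{equation}\label{eq:levels}
 \sum_{i<j}\Gamma_i\Gamma_j\lambda^{a_{ij}}
 =\sum_{i<j}\Gamma_i\Gamma_j\lambda^{-b_{ij}}.
\end{equation}
Consequently
\begin{equation}\label{eq:residue}
 \sum_{i<j}\Gamma_i\Gamma_j\ord_Ps_{ij}=0.
\end{equation}
Moreover, $\B$ lies on a quadric $Q_k=0$ with $\|k\|_\infty=1$, so $r\ge1$.
\end{proposition}

\begin{proof}
Let $(z,w)$ and $(\tilde z,\tilde w)$ be any two solutions of
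\eqref{eq:complex} in a field. Substituting first for $w_i$, and then instead
for $\tilde z_i$, gives
\[
 \sum_{i<j}\Gamma_i\Gamma_j\frac{\tilde z_{ij}}{z_{ij}}
 =\sum_i\Gamma_i\tilde z_iw_i
 =\sum_{i<j}\Gamma_i\Gamma_j\frac{w_{ij}}{\tilde w_{ij}}.
\]
Expand $(z,w)$ in Laurent series in a local parameter $t$ at $P$. For
$\lambda\in K^*$, take $(\tilde z,\tilde w)=(z(\lambda t),w(\lambda t))$. The
constant term of the identity is \eqref{eq:levels}. Differentiating
\eqref{eq:levels} at $\lambda=1$ gives \eqref{eq:residue}.

Comparing coefficients of $\lambda^n$ in \eqref{eq:levels} gives $Q_k(\G)=0$,
where
\[
 k_{ij}=1_{\{a_{ij}=n\}}-1_{\{b_{ij}=-n\}}\in\{-1,0,1\}.
\]
Suppose $k=0$ for all $P$ and $n$. Then $a_{ij}=-b_{ij}$ at every $P$. On the
three sides of a triangle, the minimum of $a$ is attained at least twice, and
so is the minimum of $b=-a$. The three values of $a$ are therefore equal.
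Hence all $a_{ij}$ agree at each $P$, and the ratios of the $z_{ij}$ have no
zeros or poles. This contradicts (R3).
\end{proof}

Let $\RR$ be the complex vector space of symmetric $N\times N$ matrices $M$
with zero diagonal whose quadratic form vanishes on $\B$. We write
$M(u,u')=\sum_{i,j}M_{ij}u_iu_j'$. A family indexed by the pairs $i<j$ is
regarded as a symmetric matrix with zero diagonal. Thus \eqref{eq:residue}
says that $(\ord_Ps_{ij})\in\RR$ for every $P$.

Fix a smooth complex point $b$ of $\B$. Let $\T\subset\C^N$ be the tangent
space at $b$, and let $\T^\perp$ be its annihilator for the standard bilinear
form. Then $\dim\T^\perp=r$.

\begin{lemma}\label{lem:quadrics}
\begin{enumerate}
\item[(a)] If $v$ is a $\Q$-valued valuation on a field containing all the
$x_i$, then $\bigl(v(s_{ij}/s_{ij}')\bigr)\in\RR$.
\item[(b)] The restrictions to $\T$ of the forms in $\RR$ span a space of
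dimension at most $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(n_{ij})_{i<j}$ be an integer vector orthogonal to all the vectors
$(\ord_Ps_{ij})_{i<j}$. The function $\prod s_{ij}^{n_{ij}}$ has no zeros or
poles, so it lies in $K$. Hence $\prod(s_{ij}/s_{ij}')^{n_{ij}}=1$, and
$\bigl(v(s_{ij}/s_{ij}')\bigr)$ is orthogonal to $(n_{ij})$. It therefore
lies in the span of the vectors $(\ord_Ps_{ij})$.

(b) For $M\in\RR$ we have $Mb\in\T^\perp$. Suppose $Mb=0$. Any $u\in\T$ is
tangent to an analytic arc $b+tu+O(t^2)$ in $\B$. Along this arc the
quadratic form equals $t^2M(u,u)+O(t^3)$, so $M(u,u)=0$. Thus the restriction
map factors through $M\mapsto Mb\in\T^\perp$.
\end{proof}

\section{Rigidity and the codimension bound}\label{sec:rigidity}

We bound the transcendence degree in \eqref{eq:trdeg} in three steps. The
positions of $O(r)$ vortices determine the ratios $s_{ij}/s_{ij}'$ for all
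remaining pairs. With $O(r)$ further parameters, these ratios determine all
positions. Finally, the positions nearly determine the circulations.

\subsection{Determining the distance ratios}

\begin{proposition}\label{prop:ratios}
There is a set $S\subset[N]$ with $|S|\le7r+5$ such that, for all distinct
$i,j\notin S$, the ratio $s_{ij}/s_{ij}'$ is algebraic over
$\C(x_l:l\in S)$.
\end{proposition}

\begin{proof}
\emph{Choice of $S$.}
Choose $D\subset[N]$ such that the coordinate projection $\T^\perp\to\C^D$ is
an isomorphism. Then $\T$ has a basis
\[
 t_i=e_i+h_i\quad(i\notin D),\qquad h_i\text{ supported in }D,
\]
where the $e_i$ are the standard basis vectors. Put
$\mathcal N=\T^\perp+\C\one$, with $\one=(1,\ldots,1)$, and regard the $N$
coordinates as linear functionals on $\mathcal N$. Choose disjoint sets
$D_1\supset D$ and $D_2,\ldots,D_5$ successively, so that $D_a$ indexes a
basis for the span of the coordinates outside $D_1\cup\dots\cup D_{a-1}$.
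Each $D_a$ has at most $r+1$ elements.

By Lemma~\ref{lem:quadrics}(b), the functionals $M\mapsto M(t_i,t_j)$ on
$\RR$ are spanned by at most $r$ of them. Let $S$ consist of
$D_1,\ldots,D_5$ and the indices of these pairs. Then $|S|\le7r+5$, and $S$
has two properties.
\begin{enumerate}
\item[(S1)] If $M\in\RR$ vanishes on $S\times S$, then it vanishes on
$\T\times\T$.
\item[(S2)] If $\nu\in\mathcal N$ has at most four nonzero coordinates in
$S$, then it has none outside $S$.
\end{enumerate}
Property (S1) holds because the vectors $t_i,t_j$ in the chosen pairs are
supported in $S$. For (S2), a nonzero coordinate outside $S$ forces a nonzero
coordinate in each of the five sets $D_a$.

\smallskip
\emph{The matrix of a valuation.}
Let $L$ be the algebraic closure of $\C(x_l:l\in S)$. Any element of
$L(x_1,\ldots,x_N)$ outside $L$ has nonzero value under some $\Q$-valued
valuation that is trivial on $L$. So let $v$ be any $\Q$-valued valuation of
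this field that is trivial on $L$, and put
$M=\bigl(v(s_{ij}/s_{ij}')\bigr)$. It suffices to prove that $M_{ij}=0$ for
$i,j\notin S$. By Lemma~\ref{lem:quadrics}(a), $M\in\RR$. It vanishes on
$S\times S$, hence on $\T\times\T$.

Fix $j\notin S$. The $z_i$ with $i\in S$ are distinct elements of $L$. If
$v(z_j)<0$, then $v(z_{ij})=v(z_j)$ for all $i\in S$. Otherwise $v(z_{ij})=0$
for all but at most one $i\in S$. The same applies to $w$, $z'$ and $w'$.
Hence there is $\mu_j\in\Q$ such that
\begin{equation}\label{eq:sparse}
 M_{ij}=\mu_j\quad\text{for all but at most four }i\in S.
\end{equation}
Let $\nu_j\in\T^\perp$ be the vector with $\nu_j(d)=M_{dj}$ for $d\in D$.
For $i\notin D$, the relation $\nu_j\cdot t_i=0$ gives
$M(h_i,e_j)=-\nu_j(i)$. Expanding $M(t_i,t_j)=0$, we obtain
\begin{align}
 M_{ij}&=\nu_j(i)&&(i\in S),\label{eq:inS}\\
 M_{ij}&=\nu_j(i)+\nu_i(j)&&(i\notin S).\label{eq:outS}
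\end{align}
Here \eqref{eq:inS} holds by definition for $i\in D$, and $i=j$ is allowed in
\eqref{eq:outS}. By \eqref{eq:sparse}, \eqref{eq:inS} and (S2), the vector
$\nu_j-\mu_j\one$ vanishes outside $S$. Thus \eqref{eq:outS} becomes
$M_{ij}=\mu_i+\mu_j$ for all $i,j\notin S$. Since $M_{jj}=0$, every $\mu_j$
is zero.
\end{proof}

\subsection{Determining the positions}

Put $V=[N]\setminus S$. For $\xi\in\Omega^4$, define
\[
 \tau(\xi)=(1,\xi_1,\xi_2,\xi_1\xi_2)\otimes(1,\xi_3,\xi_4,\xi_3\xi_4)
 \in\Omega^{16}.
\]
Choose $G\subset V$ with $|G|\le16$ such that the $\tau(x_i)$ with $i\in G$
span the same $\Omega$-space as the $\tau(x_i)$ with $i\in V$. Let $L_1$ be
the algebraic closure of $\C(x_l:l\in S\cup G)$. Call $j\in V$ \emph{mobile}
if $x_j\notin L_1^4$.

\begin{lemma}\label{lem:mobile}
If $j$ is mobile, then one of the following holds.
\begin{enumerate}
\item[(a)] One of $z_V,w_V$ is rigid.
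\item[(b)] $V=V_1\cup V_2$, where $V_1$ and $V_2$ are frozen and both contain
$j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an algebraically closed field $L'\supset L_1$ over which $x_j$ has
transcendence degree one. Let $Y\subset\Omega^4$ be the irreducible curve
over $L'$ with generic point $x_j$. Denote its coordinate functions by
$Z,W,Z',W'$. For $\xi\in\Omega^4$, consider the functions
\[
 f_\xi=(Z-\xi_1)(W-\xi_2),\qquad f_\xi'=(Z'-\xi_3)(W'-\xi_4)
\]
in the coordinate ring $\Omega[Y]$. Each of $f_\xi$, $f_\xi'$ and
$f_\xi\wedge f_\xi'\in\bigwedge^2_\Omega\Omega[Y]$ depends linearly on
$\tau(\xi)$.

For $i\in G$, Proposition~\ref{prop:ratios} shows that
$f_{x_i}-(s_{ij}/s_{ij}')f_{x_i}'$ has coefficients in $L'$. It vanishes at
$x_j$, hence on $Y$. By the choice of $G$, we get $f_\xi\wedge f_\xi'=0$ for
$\xi=x_i$ and every $i\in V$, \emph{including $i=j$}. This condition on $\xi$
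is closed and defined over $L'$. Therefore
\begin{equation}\label{eq:dependent}
 f_\xi\text{ and }f_\xi'\text{ are linearly dependent for all }
 \xi\in Y\cup\{x_i:i\in V\}.
\end{equation}
For $\xi=x_i$ with $i\ne j$ both functions are nonzero, since their values at
$x_j$ are $s_{ij}$ and $s_{ij}'$.

\smallskip
\emph{Case 1: some coordinate is constant on $Y$.}
We show that one of $z_V,w_V$ is affinely equivalent to one of $z_V',w_V'$,
which gives (a) by (R1). This assertion and \eqref{eq:dependent} are
symmetric in the relevant coordinates, so we may assume that $W$ is constant.
Then $f_{x_i}'$ lies in the span of $1$ and $Z$ for each $i\in G$. By
linearity in $\tau$, so does $f_{x_j}'$.

The point $x_j$ is generic on $Y$. It is therefore smooth, and a nonzero
function in the span of $1$ and $Z$ has at most a simple zero there. But
$f_{x_j}'=(Z'-z_j')(W'-w_j')$ vanishes to order at least two. Hence
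$f_{x_j}'=0$, and one of $Z',W'$ is constant, say $W'$. For $i\in
V\setminus\{j\}$, the functions $Z-z_i$ and $Z'-z_i'$ are now proportional
and nonzero. As $Y$ is a curve, both are nonconstant. Thus
$Z'=\alpha Z+\beta$ with $\alpha\ne0$, and $z_i'=\alpha z_i+\beta$. Evaluating
at $x_j$ gives the same relation for $i=j$.

\smallskip
\emph{Case 2: no coordinate is constant on $Y$.}
The quotient $f_\xi(\eta)/f_\xi'(\eta)$ is a nonzero rational function of
$(\xi,\eta)\in Y\times Y$. It is symmetric, and by \eqref{eq:dependent} it is
independent of $\eta$. So it is a constant $c\ne0$. The quadratic form
\[
 \det\begin{pmatrix}u_1&cu_3\\u_4&u_2\end{pmatrix}
\]
then vanishes on every difference $u=\xi-\eta$ of points of $Y$. By
polarization it vanishes on the span of these differences. A linear space of
singular $2\times2$ matrices has a common right or left kernel vector. Since
no coordinate is constant, we obtain, after possibly interchanging the two
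primed coordinates,
\[
 Z'=\alpha Z+\beta,\qquad W'=\alpha'W+\beta',\qquad\alpha\alpha'\ne0.
\]
Put $\tilde z_i=(z_i'-\beta)/\alpha$ and
$\tilde w_i=(w_i'-\beta')/\alpha'$. For $i\in V\setminus\{j\}$,
\eqref{eq:dependent} gives constants $\lambda_i\ne0$ with
\begin{equation}\label{eq:fold}
 (Z-z_i)(W-w_i)=\lambda_i(Z-\tilde z_i)(W-\tilde w_i)\quad\text{on }Y.
\end{equation}
Let $V_1=\{i\in V:\tilde z_i=z_i,\ \tilde w_i=w_i\}$. This set contains $j$
and is frozen by (R1). If $V_1=V$, take $V_2=V$.

Otherwise, for some $i$, \eqref{eq:fold} is a nontrivial relation of degree
at most one in each of $Z,W$. Hence $W=\phi(Z)$ for a M\"obius map $\phi$.
Comparing the divisors of the two sides of \eqref{eq:fold} on the $Z$-line
gives
\[
 [z_i]+[\phi^{-1}(w_i)]=[\tilde z_i]+[\phi^{-1}(\tilde w_i)].
\]
So every $i\in V\setminus V_1$ belongs to
\[
 V_2=\{i\in V:\tilde z_i=\phi^{-1}(w_i),\ \tilde w_i=\phi(z_i)\}.
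\]
This set is frozen by (R1), and it contains $j$ because $w_j=\phi(z_j)$.
\end{proof}

\begin{lemma}\label{lem:frozen}
If $A$ is frozen and $|A|>4r+4$, then $z_A$ and $w_A$ are rigid.
\end{lemma}

\begin{proof}
Some M\"obius map over $K(p)$ sends the $z_i$, $i\in A$, to distinct
constants $\zeta_i\in K$ and sends $\infty$ to some $\theta\in K(p)$. The
same holds for $w_A$. Thus, for distinct $i,j\in A$,
\[
 z_{ij}=\frac{\alpha(\zeta_i-\zeta_j)}{(\theta-\zeta_i)(\theta-\zeta_j)},
 \qquad
 w_{ij}=\frac{\alpha'(\omega_i-\omega_j)}{(\eta-\omega_i)(\eta-\omega_j)},
\]
with $\alpha,\alpha',\theta,\eta\in K(p)$ and distinct $\omega_i\in K$. We
must show that $\theta$ and $\eta$ are constant. At $P\in\widehat C$ we have
$\ord_Ps_{ij}=\mu_i^P+\mu_j^P$, where
\[
 \mu_i^P=\tfrac12\ord_P(\alpha\alpha')-\ord_P(\theta-\zeta_i)
          -\ord_P(\eta-\omega_i).
\]
Let $\mathcal U\subset\C^A$ be the span of the vectors $\mu^P$. For each
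$\mu\in\mathcal U$ there is $M\in\RR$ with $M_{ij}=\mu_i+\mu_j$ for distinct
$i,j\in A$.

Let $\T'$ consist of the $u\in\T$ that are supported in $A$ and satisfy
$\sum u_i=0$. Then $\dim\T'\ge|A|-r-1$, and
\[
 M(u,u)=-2\sum_{i\in A}\mu_iu_i^2\qquad(u\in\T').
\]
The linear map sending $\mu\in\C^A$ to the form $\sum\mu_iu_i^2$ on $\T'$ has
rank at least $\dim\T'$, because the squares of independent linear forms are
independent. Its kernel thus has dimension at most $r+1$. By
Lemma~\ref{lem:quadrics}(b), the image of $\mathcal U$ has dimension at most
$r$. Hence $\dim(\mathcal U+\C\one)\le2r+2$.

Suppose $\theta$ is nonconstant. For $i\in A$, choose a zero $P$ of
$\theta-\zeta_i$. The vector $(\ord_P(\eta-\omega_l))_{l\in A}$ is a multiple
of $\one$ plus a nonnegative vector with at most one nonzero entry. So $\mu^P$
differs from a multiple of $\one$ by a vector whose support contains $i$ and
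has at most two elements. These vectors span a space of dimension at least
$|A|/2$. This gives $|A|\le4r+4$, a contradiction. The argument for $\eta$ is
the same.
\end{proof}

\begin{proposition}\label{prop:positions}
If $N>40r+95$, then
\[
 \trdeg_{\C}\C(x_1,\ldots,x_N)\le35r+85.
\]
\end{proposition}

\begin{proof}
If there are at most two mobile indices, all positions are algebraic over
the $x_l$ for at most $(7r+5)+16+2$ indices. The transcendence degree is then
at most $28r+92\le35r+85$. Assume from now on that there are at least three
mobile indices.

\smallskip
\emph{A large rigid set.}
We claim that there is $A\subset V$ with $|V\setminus A|\le2$ such that $z_A$
or $w_A$ is rigid. If alternative (a) of Lemma~\ref{lem:mobile} holds, take
$A=V$. Otherwise let $A$ be a frozen subset of $V$ of maximum size, so that
$|A|\ge|V|/2\ge5$. For a mobile $j$, one of its sets $V_1,V_2$ meets $A$ in at
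least three elements. By (R2) and maximality, that set is contained in $A$.
It follows that $j\in A$ and that $(V\setminus A)\cup\{j\}$ is frozen.

Suppose $|V\setminus A|\ge3$. By (R2), the union of $V\setminus A$ with three
mobile indices is frozen. It has three elements in common with $A$, so $V$ is
frozen, contrary to the maximality of $A$. Hence $|V\setminus A|\le2$. Now
$|A|\ge N-7r-7>4r+4$, and Lemma~\ref{lem:frozen} proves the claim.

\smallskip
\emph{Using the vortex equations.}
By symmetry we may assume that $z_A$ is rigid. Choose three indices in $A$ for
which the points $(w_i,w_i')\in\Omega^2$ are not collinear. If there are no
such indices, choose any three. Let $L_2$ be the algebraic closure of the
field generated over $\C$ by $x_i$ for these three indices and by
$x_l,\Gamma_l$ for all $l\notin A$. Then
\[
 \trdeg_{\C}L_2\le12+5(7r+7)=35r+47.
\]
It remains to show that $x_j\in L_2^4$ for every $j\in A$.

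By (R1), $z_j'=\alpha z_j+\beta$ on $A$, with $\alpha\in L_2^*$ and
$\beta\in L_2$. Put $\tilde z_l=(z_l'-\beta)/\alpha$. Subtracting the
equations \eqref{eq:complex} at $p$ and $p'$ gives, for $j\in A$,
\begin{equation}\label{eq:field}
 \alpha w_j'-w_j=f(z_j),\qquad
 f(X)=\sum_{l\notin A}\Gamma_l
   \left(\frac1{X-\tilde z_l}-\frac1{X-z_l}\right)\in L_2(X).
\end{equation}
If $f$ were zero, the $\tilde z_l$ with $l\notin A$ would be a permutation of
the $z_l$ with $l\notin A$. Then $z_{[N]}$ would be rigid by (R1), contrary
to (R3). Thus $f\ne0$. Since $f$ vanishes to order at least two at infinity,
it has degree at least two.

Proposition~\ref{prop:ratios} gives
$w_{ij}/w_{ij}'=\alpha s_{ij}/s_{ij}'\in L_2$ for distinct $i,j\in A$. Suppose
the three chosen points are not collinear. Every other point $(w_j,w_j')$
with $j\in A$ is joined to them by three lines defined over $L_2$, and these
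lines are not all equal. Hence $w_j,w_j'\in L_2$. By \eqref{eq:field},
$z_j\in L_2$, and then $z_j'\in L_2$.

In the remaining case, $w_j'=\alpha'w_j+\beta'$ on $A$, with
$\alpha'\in L_2^*$ and $\beta'\in L_2$. The argument for \eqref{eq:field}
gives $\alpha'z_j'-z_j=g(w_j)$, where $g\in L_2(X)$ has degree at least two.
With $\kappa=\alpha\alpha'-1$, we have
\[
 \kappa w_j+\alpha\beta'=f(z_j),\qquad
 \kappa z_j+\alpha'\beta=g(w_j).
\]
If $\kappa=0$, these equations give $z_j,w_j\in L_2$. If $\kappa\ne0$, they
show that $z_j$ is a fixed point of a rational function over $L_2$ of degree
at least four. Again $z_j,w_j\in L_2$. In both cases $x_j\in L_2^4$.
\end{proof}

\subsection{Determining the circulations}

\begin{lemma}\label{lem:cauchy}
Let $z_1,\ldots,z_N\in\Omega$ be distinct. The solutions $\gamma\in\Omega^N$
of
\[
 \sum_{j\ne i}\frac{\gamma_j}{z_i-z_j}=0,\qquad i\in[N],
\]
form a space of dimension at most $\sqrt N$.
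\end{lemma}

\begin{proof}
Let $m\ge1$ be the dimension, and put $\Pi=\prod_i(X-z_i)$. The polynomials
\[
 g_\gamma=\Pi\sum_j\frac{\gamma_j}{X-z_j}
\]
form an $m$-dimensional space of polynomials of degree less than $N$. The
equations say that the Laurent series of $g_\gamma/\Pi$ at $z_i$ has no
constant term. So no $g_\gamma$ vanishes to order exactly one at $z_i$.

Take a basis with distinct vanishing orders at $z_i$. These orders have sum
at least $0+2+3+\dots+m=\binom m2+m-1$. The Wronskian of the space therefore
vanishes to order at least $m-1$ at each $z_i$. A basis with distinct degrees
shows that the Wronskian, which is nonzero, has degree at most
\[
 \sum_{a=1}^m(N-a)-\binom m2=m(N-m).
\]
Hence $N(m-1)\le m(N-m)$, that is, $m^2\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and
Corollary~\ref{cor:constraints}]
Part (i) follows from Lemma~\ref{lem:xue} and the definition of $\F_N$. Part
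(iii) is contained in Proposition~\ref{prop:levels}.

For (ii), suppose a component $\B$ has codimension $r$ with $N>40r+95$. The
equations $w_i=\sum_{j\ne i}\Gamma_j/z_{ij}$ are linear in $\G$. By
Lemma~\ref{lem:cauchy}, they place $\G$ in an affine space of dimension at
most $\sqrt N$ defined over $\C(x_1,\ldots,x_N)$. Combining
\eqref{eq:trdeg} with Proposition~\ref{prop:positions}, we get
\[
 N-r+2\le35r+85+\sqrt N.
\]
Since $\sqrt N\le N/10+5/2$, this gives $N\le40r+95$, a contradiction.

Every component of the zero set of $n$ polynomials has codimension at most
$n$. For $n<(N-95)/40$, part (ii) shows that it is not contained in $\F_N$.
Applied to the complexification of $H$, this shows that $H\cap\F_N$ is a
proper real algebraic subset of $H$. Such a subset is closed, nowhere dense
and of measure zero in $H$.
\end{proof}

\section{Continua with one negative circulation}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
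Put $\varepsilon_a=-1$ for $1\le a\le m$ and $\varepsilon_a=1$ for
$m<a\le2m$. On the chamber $\xi_1<\dots<\xi_{2m}$, consider
\[
 2\sum_{a<b}\log(\xi_b-\xi_a)-\sum_a\varepsilon_a\xi_a .
\]
This function is translation invariant, and
$\sum_a\varepsilon_a\xi_a\ge\xi_{2m}-\xi_1$. Modulo translations, it tends to
$-\infty$ at the boundary of the chamber and at infinity. At a maximum,
\[
 \sum_{b\ne a}\frac2{\xi_a-\xi_b}=\varepsilon_a,\qquad1\le a\le2m.
\]
For $u\in(\xi_m,\xi_{m+1})$, let $\zeta_a=\sqrt{\xi_a-u}$. This number is
imaginary for $a\le m$ and real for $a>m$, so
$\overline{\zeta_a}=\varepsilon_a\zeta_a$. Place unit vortices at the $4m$
points $\pm\zeta_a$ and a vortex of circulation $-\frac12$ at the origin. At
$\zeta_a$, the right side of \eqref{eq:zeta} equals
\[
 \sum_{b\ne a}\frac{2\zeta_a}{\zeta_a^2-\zeta_b^2}
 +\frac1{2\zeta_a}-\frac1{2\zeta_a}
 =\varepsilon_a\zeta_a=\overline{\zeta_a}.
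\]
The equations at $-\zeta_a$ and at the origin follow by symmetry. Thus
\eqref{eq:physical} holds with $c=0$ and $\lambda=1$. The similarity invariant
$|\zeta_{m+1}/\zeta_m|^2=(\xi_{m+1}-u)/(u-\xi_m)$ is strictly decreasing in
$u$, so these configurations are pairwise nonsimilar.
\end{proof}

\end{document}
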